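\documentclass[a4paper,leqno]{amsart}
\usepackage[utf8]{inputenc}
\usepackage{amssymb,amsmath,amsthm}
\usepackage[hidelinks]{hyperref}

\newcommand{\N}{\mathbb{N}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\K}{\mathbb{K}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\HH}{\mathbb{H}}
\newcommand{\SL}{\mathrm{SL}}
\newcommand{\GL}{\mathrm{GL}}
\newcommand{\SO}{\mathrm{SO}}
\newcommand{\ee}{\mathbf{e}}
\newcommand{\ff}{\mathbf{f}}
\newcommand{\Zp}{\Z^{d}_{\mathrm{prim}}}
\newcommand{\Acal}{\mathcal{A}}
\newcommand{\Bcal}{\mathcal{B}}
\newcommand{\Dcal}{\mathcal{D}}
\newcommand{\Fcal}{\mathcal{F}}
\newcommand{\Kcal}{\mathcal{K}}
\newcommand{\Ncal}{\mathcal{N}}
\newcommand{\Pcal}{\mathcal{P}}
\newcommand{\Scal}{\mathcal{S}}
\newcommand{\Tcal}{\mathcal{T}}
\newcommand{\Vcal}{\mathcal{V}}
\newcommand{\Maj}{\mathfrak{M}}
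\newcommand{\der}{\,\mathrm{d}}
\newcommand{\dist}[1]{\lVert #1\rVert_{\T}}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{remark}\newtheorem{remark}[theorem]{Remark}
\theoremstyle{definition}\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}

\begin{document}
\title[Rational points of varieties on horospheres]{Primitive rational points of algebraic varieties on expanding horospheres}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Consider a smooth complete intersection whose dimension is large in terms of its degree. We prove that its rational points of a single denominator equidistribute on expanding horospheres in the space of lattices. This holds with a power saving, and jointly at finitely many times up to and including the time at which the points start to diverge. It follows that the orthogonal lattices and grids of the integer points equidistribute. In large dimension, this extends the theorems of Einsiedler, Mozes, Shah and Shapira for hyperplanes and of Aka, Einsiedler and Shapira for spheres to equations of every degree. For congruences to a prime modulus, the required dimension is independent of the degree. No group is assumed to act on the variety.
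\end{abstract}
\maketitle

\section{Introduction}
The primitive rational points of a given denominator equidistribute on expanding horospheres. We show that they still do so when they are required to satisfy polynomial equations in sufficiently many variables. We begin with the known cases and then state the results.

\subsection{Motivation}
Let $d=n+1$, $G=\SL_d(\R)$ and $\Gamma=\SL_d(\Z)$. Vectors are rows, written $x=(x',x_d)$, and $\ee=(0,\dots,0,1)$. We identify $\Gamma g\in X=\Gamma\backslash G$ with the lattice $\Z^dg$. For $s,t\in\R^n$ and $y>0$ put
\[
u_t=\begin{pmatrix}I_n&0\\-t&1\end{pmatrix},\qquad
v_s=\begin{pmatrix}I_n&s^{T}\\0&1\end{pmatrix},\qquad
a(y)=\begin{pmatrix}y^{1/n}I_n&0\\0&y^{-1}\end{pmatrix},
\]
so that
\begin{equation}\label{eq:conj}
a(y)^{-1}u_ta(y)=u_{y^{d/n}t},\qquad a(y)^{-1}v_sa(y)=v_{y^{-d/n}s}.
\end{equation}
Let $H\cong\SL_n(\R)\ltimes\R^n$ be the stabilizer of $\ee$. The closed orbit $Y=\Gamma H$ consists of the lattices having $\ee$ as a primitive vector. Both $X$ and $Y$ carry invariant probability measures.

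If $(p,q)\in\Z^n\times\N$ is primitive, the lattice $\Gamma u_{p/q}a(y)$ contains $(q/y)\ee$. It lies in $Y$ for $y=q$ and diverges afterwards. One therefore wants to know the distribution of the points
\begin{equation}\label{eq:points}
\Gamma u_{p/q}a(q^{\alpha})\qquad(0<\alpha\le1).
\end{equation}
For $\alpha=1$, Marklof \cite{M10} proved equidistribution in $Y$ on average over $q$. Einsiedler, Mozes, Shah and Shapira \cite{EMSS16} removed the average, and rates were obtained in \cite{LM18,EHL18,ELS22}. Intermediate times were treated by Einsiedler, Luethi and Shah \cite{ELuS19} for the modular surface and by Luethi \cite{Lu19} for Hilbert modular surfaces. On the modular surface one may also restrict the numerators to values of monomials \cite{ELuS19} or weight them by trace functions \cite{FKM15}. These algebraic conditions have density $q^{-o(1)}$.

The endpoint $\alpha=1$ has a classical meaning. To a point of $Y$, attach the set of vectors of the dual lattice with last coordinate $1$. This identifies $Y$ with the space of grids, that is, of translates of unimodular lattices in $\R^n$. Given $x\in\Zp$, choose $\varrho\in\SO(d)$ with $x\varrho=|x|\ee$ and set
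\[
\Delta_x=\Gamma\varrho\,a(|x|)\,\SO(n)\in Y/\SO(n).
\]
Up to rotation and scaling, this \emph{orthogonal grid} is $\{m\in\Z^d:m\cdot x=1\}$, and its underlying lattice is $\Z^d\cap x^{\perp}$. Schmidt \cite{Sch98} proved equidistribution of the lattices $\Z^d\cap x^\perp$ for $x$ in large balls. The theorem of \cite{EMSS16} concerns the hyperplanes $x_d=q$. Aka, Einsiedler and Shapira \cite{AES16a} treated the spheres $|x|^2=N$ for $d\ge4$, with a congruence condition if $d\le5$, and Einsiedler, R\"uhr and Wirth \cite{ERW19} gave an effective version for the lattices. For $d=3$ see \cite{AES16b,BBR26}.

The proofs for hyperplanes and spheres rest on a large algebraic group preserving the equation. A nonsingular form of degree at least three has only finitely many linear symmetries, and to our knowledge no equidistribution theorem of this kind was available for such a form. The closest result we know is due to Browning and Sawin \cite{BS19}. They use the circle method to show that a different lattice, the tangent lattice, is rarely very skew.

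\subsection{Setup}
For a form $F$ over an algebraically closed field, let $\Sigma(F)$ be the affine cone $\{\nabla F=0\}$. We call a system $F_1,\dots,F_R$ of forms of degrees at least two in $d$ variables \emph{regular} if
\[
\dim\Sigma(F)\le d/3
\]
for every non-trivial linear combination $F$ of forms $F_i$ of a common degree. If the $F_i$ define a smooth projective complete intersection, then $\Sigma(F)$ meets their common zero set only at the origin, so $\dim\Sigma(F)\le R$. Such a system is therefore regular when $d\ge3R$.

Fix $l\ge0$ and times $0<\alpha_1<\dots<\alpha_l<1$. Our test functions are $w\in C_c^\infty(\R^n)$, $f_0\in C_b^\infty(Y)$ and $f_1,\dots,f_l\in C_b^\infty(X)$. The subscript $b$ means that all derivatives along left-invariant vector fields are bounded. A Sobolev norm $\Scal$ will mean a $C^j$-norm for some $j$. We abbreviate
\[
\ff(p,q)=f_0\big(\Gamma u_{p/q}a(q)\big)\prod_{i=1}^lf_i\big(\Gamma u_{p/q}a(q^{\alpha_i})\big),\qquad
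\mu(\ff)=\int_Yf_0\ \prod_{i=1}^l\int_Xf_i,
\]
and $\Scal(w,\ff)=\Scal(w)\prod_{i=0}^l\Scal(f_i)$. For integral forms $F_i$ and $N\in\Z^R$ let
\[
\Pcal_q(N)=\big\{p\in\Z^n:\ \gcd(p,q)=1,\ F_i(p,q)=N_i\ \text{for }1\le i\le R\big\}.
\]
Thus $\Pcal_q(0)$ lists the rational points of denominator $q$ on the variety defined by the $F_i$.

\begin{theorem}\label{thm:main}
Let $F_1,\dots,F_R$ be integral forms of degrees $k_1,\dots,k_R\ge2$ in $d$ variables which are regular over $\C$. Put $k=\max k_i$ and $k_*=\sum k_i$. Assume that $d\ge50R^2k!\,2^k$, or that all degrees are equal and $d\ge50R^2k2^k$. Then there are $\kappa>0$ and a Sobolev norm $\Scal$ such that for all $q\in\N$ and $N\in\Z^R$
\[
\bigg|\sum_{p\in\Pcal_q(N)}w(p/q)\big(\ff(p,q)-\mu(\ff)\big)\bigg|\ll q^{n-k_*-\kappa}\,\Scal(w,\ff).
\]
The implicit constant depends only on the forms, the times, and a compact set containing the support of $w$.
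\end{theorem}

The expected number of terms is of order $q^{n-k_*}$, and the circle method confirms this under the usual local conditions \cite{Bi62,BH17}. Whenever the count has this order, the points \eqref{eq:points} at the times $\alpha_1,\dots,\alpha_l,1$ equidistribute in $X^l\times Y$ at a polynomial rate, independently of the position of $p/q$. For example, let $k$ be even and $n\ge50k2^k$. By the asymptotic formula in Waring's problem, the conclusion applies to the points of prime denominator $q\to\infty$ on the Fermat hypersurface $t_1^k+\dots+t_n^k=1$.

Summation over $q$ gives the higher degree analogue of \cite{AES16a,ERW19}.

\begin{corollary}\label{cor:grids}
Let the forms be as in Theorem~\ref{thm:main}. There is $\kappa>0$ such that for $W\in C_c^\infty(\R^d\setminus\{0\})$ and $\SO(n)$-invariant $f\in C_b^\infty(Y)$ we have, uniformly in $P\ge1$ and $N\in\Z^R$,
\[
\sum_{\substack{x\in\Zp\\F_i(x)=N_i\ (1\le i\le R)}}W(x/P)\Big(f(\Delta_x)-\int_Yf\Big)\ll_{W,f}P^{d-k_*-\kappa}.
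\]
\end{corollary}

In particular, let $F$ be a positive definite nonsingular form of degree $k$ in $d\ge50k2^k$ variables. The orthogonal grids of the primitive solutions of $F(x)=N$ equidistribute, independently of the direction of $x$, along every sequence of $N\to\infty$ having $\gg N^{d/k-1}$ such solutions.

Summing Theorem~\ref{thm:main} over $N$ in a residue class, one may replace the equations by congruences modulo $q$, for arbitrary $q$. For prime $q$ more is true.

\begin{theorem}\label{thm:modq}
Let $k\ge2$ and $1\le R\le n/600$. There are $\kappa>0$ and a Sobolev norm $\Scal$ with the following property. Let $q$ be prime. Let $V\subseteq\F_q^n$ be the zero set of $R$ polynomials of degrees between $2$ and $k$ whose leading forms define a smooth complete intersection in $\mathbb{P}^{n-1}$. Then
\[
\bigg|\frac1{q^{n-R}}\sum_{\substack{p\in\Z^n\\p\bmod q\,\in\,V\setminus\{0\}}}w(p/q)\,\ff(p,q)-\mu(\ff)\int_{\R^n}w\bigg|\ll q^{-\kappa}\,\Scal(w,\ff).
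\]
The implicit constant depends only on $n$, $k$, the times, and a compact set containing the support of $w$.
\end{theorem}

\begin{remark}
For one nonsingular form, Birch's count of the solutions requires $d>(k-1)2^k$, so our hypothesis is stronger only by an absolute factor. We have not optimized the constants or computed $\kappa$. The method needs large dimension. It says nothing about $d=3$ or about the Hilbert modular surfaces of \cite{Lu19}.
\end{remark}

We sketch the proof for a single form $F$. Regard $\ff$ as a function of $x=(p,q)$. By the circle method we must bound its correlation with $e(\theta_0x_d+\theta_1F(x))$, and for most $\theta$ we must save more than $q^{k+1}$.

The main point is to use symmetries of $\ff$ in place of symmetries of $F$. Moving the starting point $u_{p/q}$ by $v_s$ with $|s|\le B$ hardly changes the later part of the trajectory. Bringing the new starting point back to a compact set replaces $x$ by $x\gamma$ for some $\gamma\in\Gamma$ of norm $O(B)$. We average over $s$ and remove $\ff$ by the Cauchy--Schwarz inequality. What remains are ordinary Weyl sums for the forms
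\[
F(x)-F(x\gamma).
\]
Weyl's inequality applies unless this form has a large singular locus. We show that the matrices $\gamma$ for which this happens lie in a variety of codimension about $d^2/9$, and that they carry a proportion $O(B^{-d/10})$ of the average. For large $d$, a small power $B$ of $q$ therefore gives the required saving. A spectral gap is needed only for $\theta$ very close to rationals of very small denominator.

The combination of averaging and Cauchy--Schwarz is Venkatesh's \cite{Ve10}. It appears as the discrepancy trick in \cite{AE16,Lu19}, where the averaging preserves the set of points. Bourgain and Kontorovich \cite{BK14} used products of matrices to produce bilinear forms on minor arcs. The thickening in Section~\ref{sec:weights} is Margulis's, in the form used by Marklof \cite{M10}.

\subsection{Organization of the paper}
Section~\ref{sec:general} collects quoted results and replaces $\ff$ by a smoothed weight. Section~\ref{sec:trick} carries out the averaging and makes no reference to the equations. Section~\ref{sec:symmetries} counts the exceptional matrices. Section~\ref{sec:sums} contains the circle method, and Section~\ref{sec:proofs} completes the proofs.

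\section{Notation and general results}\label{sec:general}
We write $e(z)=e^{2\pi iz}$, $\T=\R/\Z$, and $\dist{z}$ for the distance from $z$ to $\Z$. For a function $K$ of $x$ and a matrix $M$ we put $K^M(x)=K(xM)$.

Throughout, $P$ is a large parameter and $Z=P^\varepsilon$ for a small fixed $\varepsilon>0$. The integer $J>d$ is large in terms of $\varepsilon$, $d$, $k$ and $R$. Implicit constants may depend on these, on the times, on fixed compact sets and, in Theorem~\ref{thm:main}, on the forms. Exponents written $O(1)$ and the exponents $\kappa_0,\kappa_1,\kappa_2$ do not depend on $\varepsilon$. Only boundedly many derivatives of $w$ and the $f_i$ are used. By multilinearity we may assume that these are $O(1)$, and we omit $\Scal$ from now on.

\subsection{Quoted estimates}
Fix a real function $\chi\in C_c^\infty(\R^n)$, supported in the unit ball, which has integral $1$ and vanishing moments of orders $1,\dots,J-1$. Put $\chi_B(s)=B^{-n}\chi(s/B)$.

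\begin{lemma}\label{lem:ergodic}
Let $d\ge3$. There are $\kappa_0\in(0,1)$ and $j_0\in\N$, depending only on $d$, such that for every $\Gamma'\le\Gamma$ of finite index, every $\phi\in C_b^\infty(\Gamma'\backslash G)$ and every $B\ge1$
\[
\Big\lVert\int\chi_B(s)\phi(\,\cdot\,v_{-s})\der s-\int\phi\Big\rVert_2\ll B^{-\kappa_0}\lVert\phi\rVert_{C^{j_0}}.
\]
Here $\Gamma'\backslash G$ carries its invariant probability measure.
\end{lemma}
\begin{proof}
Assume $\int\phi=0$. Smooth matrix coefficients decay polynomially, uniformly over all unitary representations of $G$ without invariant vectors; see \cite{Oh02} and \cite[\S2.4]{KM96}. Hence $|\langle\phi(\cdot\,v_s),\phi\rangle|\ll(1+|s|)^{-2\kappa_0}\lVert\phi\rVert_{C^{j_0}}^2$. Now expand the square.
\end{proof}

By the mean value formulas of Siegel and Rogers \cite{Ro55}, if $d\ge3$ and $\Omega$ is bounded with compact support in $\R^d$, then
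\begin{equation}\label{eq:rogers}
\Gamma g\longmapsto\sum_{y\in\Z^d}\Omega(yg)\quad\text{belongs to }L^2(X).
\end{equation}

\begin{lemma}\label{lem:box}
Let $\K$ be algebraically closed and let $A_1,\dots,A_m\subseteq\K$ be finite and non-empty. Let $\Vcal\subseteq\K^m$ be a closed set of dimension at most $j$ whose components have total degree $O(1)$. Then $|\Vcal\cap\prod A_i|$ is at most a constant times the product of the $j$ largest $|A_i|$.
\end{lemma}
\begin{proof}
On an irreducible component of positive dimension some coordinate $x_i$ is non-constant. Slice by the hyperplanes $x_i=a$, $a\in A_i$, and use induction and B\'ezout's theorem. The coordinate $x_i$ is constant on the slices, so it is not used again.
\end{proof}

For a form $F$ of degree $j\ge2$ and $h=(h_1,\dots,h_{j-1})\in(\Z^d)^{j-1}$ define the multilinear forms $\Psi_m^F(h)=\partial_{x_m}\partial_{h_1}\cdots\partial_{h_{j-1}}F$ for $1\le m\le d$. The following is Weyl differencing combined with Davenport's shrinking lemma \cite[\S2]{Bi62}.

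\begin{lemma}\label{lem:birch}
Let $\phi$ be a real polynomial in $d$ variables of degree at most $j$, where $j\ge2$, and let $F$ be its homogeneous part of degree $j$. Let $1\le E\le L$. For every box $I$ with sides at most $L$,
\begin{multline*}
\Big|L^{-d}\sum_{y\in I\cap\Z^d}e(\phi(y))\Big|^{2^{j-1}}\\
\ll_{d,j}\frac{(\log2L)^d}{E^{(j-1)d}}\,\#\big\{h:\ |h|_\infty\le E,\ \dist{\Psi_m^F(h)}\le E^{j-1}L^{-j}\ \text{for all }m\big\}.
\end{multline*}
\end{lemma}

\begin{lemma}\label{lem:katz}
Let $q>k$ be prime. Let $\phi\in\F_q[x_1,\dots,x_m]$ have degree between $2$ and $k$ and leading form $F$. Let $W$ have bounded support and bounded $C^{m+1}$-norm. Then for $1\le L\le q$ and $x_0,\lambda\in\R^m$
\[
\sum_{x\in\Z^m}W\Big(\frac{x-x_0}L\Big)e\Big(\frac{\phi(x)}q+\lambda\cdot x\Big)\ll_{m,k}q^{(m+\dim\Sigma(F))/2}.
\]
\end{lemma}
\begin{proof}
Katz's extension of Deligne's theorem \cite{Ka99} gives this bound for the complete sum of $e((\phi(x)+b\cdot x)/q)$ over $\F_q^m$, for every $b$. Poisson summation expresses our sum as a linear combination of these complete sums, with coefficients of total absolute value $(L/q)^m\sum_{b\in\Z^m}|\widehat W(L(b/q-\lambda))|\ll1$.
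\end{proof}

\subsection{Weights}\label{sec:weights}
The group of all $u_ta(y)$ acts simply transitively on $\HH=\R^n\times\R_{>0}$. The element taking $\xi\in\HH$ to $\ee$ is
\[
\sigma(\xi)=u_{\xi'/\xi_d}\,a(\xi_d).
\]
Every $g$ with $\xi=\ee g^{-1}\in\HH$ is uniquely of the form $\sigma(\xi)h$ with $h\in H$. We normalize Haar measure so that $\mathrm{d}g=\mathrm{d}\xi\der h$. If $x\in\Zp$ and $xg\in\HH$, then $\Gamma g\sigma(xg)\in Y$, and this point is unchanged when $g$ is replaced by $ga(y)$.

Fix a compact set $C\subset\sigma(\HH)H$. Suppose that $g\in C$ and $x\in\R^d$, and that $\eta=xga(P)$ satisfies $|\eta-\ee|\le2/3$. Then
\begin{equation}\label{eq:position}
x/P=\eta_d\,\ee g^{-1}+O(P^{-d/n}).
\end{equation}
In particular $x/P$ lies in a fixed compact set $\Dcal\subset\HH$. Moreover $g=\sigma(x/P)g'$, where $g'$ belongs to
\[
\Ncal=\big\{g'\in\sigma(\Dcal)^{-1}C:\ |P\ee g'a(P)-\ee|\le2/3\big\}.
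\]
This set does not depend on $x$. On it the first $n$ entries of the last row are $O(P^{-d/n})$, so
\begin{equation}\label{eq:volume}
\operatorname{vol}(\Ncal)\ll P^{-d}.
\end{equation}

\begin{definition}
Let $\psi\in C^\infty(G)$ be supported in $C$, and let $\omega\in C^\infty(\R^d)$ be supported in $\{|\eta-\ee|\le1/4\}$. Assume that their derivatives of order $j$ are $O_j(Z^j)$ for $j\ge0$. The associated \emph{weight of complexity $Z$} is the function on $\Zp$ given by
\[
\Phi(x)=P^d\int_G\psi(g)\,\omega\big(xga(P)\big)\,f_0\big(\Gamma g\sigma(xg)\big)\prod_{i=1}^lf_i\big(\Gamma ga(P^{\alpha_i})\big)\der g.
\]
We call $\ff$ and $\Phi$ \emph{balanced} if $l\ge1$ and $\int_Xf_1=0$, or if $l=0$ and $\int_Yf_0=0$.
\end{definition}

By \eqref{eq:position} and \eqref{eq:volume}, a weight is $O(1)$ and is supported in $P\Dcal$.

\begin{lemma}\label{lem:thickening}
Let $P=q$. There is a weight $\Phi$ of complexity $Z$, with $C$ depending only on the support of $w$, such that for all primitive $(p,q)$
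\[
w(p/q)\,\ff(p,q)=Z^{d^2-1}\Phi(p,q)+O(Z^{-1}).
\]
\end{lemma}
\begin{proof}
Let $\varphi$ on $H$ and $\omega$ on $\R^d$ be non-negative bump functions of integral $1$ and radius $1/Z$, centred at the identity and at $\ee$. Fix $\rho\in C_c^\infty(\R_{>0})$ with $\rho(1)=1$, and put
\[
\psi(\sigma(\xi)h)=w(\xi'/\xi_d)\,\rho(\xi_d)\,\varphi(h).
\]
Since $\dim H+d=d^2-1$, the integral in the definition, formed with these $\psi$ and $\omega$, is $Z^{d^2-1}$ times a weight of complexity $Z$.

Let $x=(p,q)$ and $g=\sigma(\xi)h$. In place of $\xi$ use the variable
\[
\eta=x\sigma(\xi)a(P)=\big((P\xi_d)^{1/n}(p-q\xi'/\xi_d),\ q/(P\xi_d)\big).
\]
Its Jacobian is given by $\mathrm{d}\eta=P^d\eta_d^{\,d}\der\xi$. Writing $h_T=a(T)^{-1}ha(T)$, we are thus integrating against the measure $\varphi(h)\,\omega(\eta h_P)\,\eta_d^{-d}\der\eta\der h$. On its support $\eta=\ee+O(1/Z)$, and its mass is $1+O(1/Z)$.

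We have $\sigma(\xi)a(P)\sigma(\eta)=\sigma(x)$, since both sides take $x$ to $\ee$. Hence
\[
ga(T)=u_{p/q}a(T)\cdot\big(a(P/T)\sigma(\eta)^{-1}a(T/P)\big)\cdot h_T.
\]
For $1\le T\le P$, the last two factors are within $O(1/Z)$ of the identity by \eqref{eq:conj}. Taking $T=P$ shows also that $g\sigma(xg)=u_{p/q}a(q)h'$ with $h'=1+O(1/Z)$, and necessarily $h'\in H$. So the remaining factors of the integrand have product $w(p/q)\ff(p,q)+O(1/Z)$.
\end{proof}

\section{Averaging along the contracted horosphere}\label{sec:trick}
In this section $d\ge3$, $\Phi$ is a weight of complexity $Z$, and $K:\Z^d\to\C$ satisfies $|K|\le1$. We study
\[
S(K)=P^{-d}\sum_{x\in\Zp}K(x)\Phi(x).
\]
Let $B\ge1$ satisfy $(BZ)^2\le P$, and put
\begin{equation}\label{eq:L}
L=P/(ZB^2).
\end{equation}
Fix a fundamental domain $\Fcal$ for $\Gamma\backslash G$. Fix also a smooth $\Omega:\R^d\to[0,1]$ which equals $1$ for $|\eta-\ee|\le1/3$ and vanishes for $|\eta-\ee|\ge1/2$.

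Call $i\in\{1,\dots,l\}$ \emph{early} if $P^{\alpha_id/n}<BZ$, and \emph{late} otherwise. We split the integrand defining $\Phi$ into the factors
\begin{align*}
\psi_1(g)&=\psi(g)\prod_{i\text{ early}}f_i\big(\Gamma ga(P^{\alpha_i})\big),\\
\Theta(x,g)&=\omega\big(xga(P)\big)f_0\big(\Gamma g\sigma(xg)\big)\prod_{i\text{ late}}f_i\big(\Gamma ga(P^{\alpha_i})\big).
\end{align*}
Note that $\Theta(x\gamma,g)=\Theta(x,\gamma g)$ for $\gamma\in\Gamma$. For $y\in\Z^d$ define
\[
\psi_B(g)=\int\chi_B(s)\psi_1(gv_{-s})\der s,\qquad
\Kcal(y,g)=\sum_{\gamma\in\Gamma}K(y\gamma)\,\psi_B(\gamma^{-1}g).
\]

\begin{lemma}\label{lem:average}
We have
\[
S(K)=\int_\Fcal\sum_{y\in\Zp}\Theta(y,g)\,\Kcal(y,g)\der g+O(P^{-d}).
\]
\end{lemma}
\begin{proof}
Put $\eta=xga(P)$ and $\tilde s=P^{-d/n}s$. By \eqref{eq:conj}, the first two factors of $\Theta(x,gv_s)$ are
\[
\omega(\eta v_{\tilde s})\,f_0\big(\Gamma g\sigma(xg)\cdot\sigma(\eta)^{-1}v_{\tilde s}\,\sigma(\eta v_{\tilde s})\big).
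\]
Each derivative in $s$ therefore gains a factor $ZP^{-d/n}\le(BZ)^{-1}$. On a late factor it gains $P^{-\alpha_id/n}\le(BZ)^{-1}$. Taylor's formula and the vanishing moments of $\chi$ give
\[
\Theta(x,g)=\int\chi_B(s)\,\Theta(x,gv_s)\der s+O\big(Z^{-J}\,\Omega(xga(P))\big).
\]
By \eqref{eq:position} and \eqref{eq:volume}, the error contributes $O(Z^{-J})=O(P^{-d})$ to $S(K)$. After a change of variables the main term is
\[
\int_G\psi_B(g)\sum_{x\in\Zp}K(x)\,\Theta(x,g)\der g.
\]
Decompose $G$ into the sets $\gamma^{-1}\Fcal$ and write $x=y\gamma$.
\end{proof}

\subsection{A correlation inequality}
Let $c\ge1$ be a constant, sufficiently large in terms of $C$. For a function $K'$ on $\Z^d$ we define its largest smooth average at scale $L$ by
\[
\Acal_L(K')=\sup_{W,x_0}\Big|L^{-d}\sum_{x\in\Z^d}W\Big(\frac{x-x_0}L\Big)K'(x)\Big|.
\]
The supremum runs over $|x_0|\le cP$ and over $W$ supported in $[-1,1]^d$ with $\lVert W\rVert_{C^J}\le1$. For $t\in\R^n$ consider the tube
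\[
\Tcal_t=\{y\in\R^d:\ |y_d|\le cB,\ |y'-y_dt|\le c\}.
\]

\begin{proposition}\label{prop:correlation}
Let $\Bcal\subseteq\Gamma$, and let $N_\Bcal(t)$ be the number of $\gamma\in\Bcal$ such that all rows of $\gamma^{-1}$ lie in $\Tcal_t$. Then
\[
|S(K)|^2\ll\max_\gamma\Acal_L\big(K\overline{K^\gamma}\big)+B^{-n}\Big(1+\int_{|t|\le c}N_\Bcal(t)\der t\Big),
\]
where the maximum is over $\gamma\in\Gamma\setminus\Bcal$ with $\lVert\gamma\rVert\le cB$ and $\gamma\ee^T\ne\ee^T$.
\end{proposition}
\begin{proof}
We have $\Theta(y,g)\ll\Omega(yga(P))$. By Lemma~\ref{lem:average}, the Cauchy--Schwarz inequality and \eqref{eq:rogers},
\[
|S(K)|^2\ll P^{-2d}+\int_\Fcal\sum_{y\in\Z^d}\Omega\big(yga(P)\big)\,|\Kcal(y,g)|^2\der g.
\]
We have dropped primitivity of $y$ by positivity. Expanding the square and unfolding, the integral becomes
\[
\sum_{\gamma\in\Gamma}\sum_{x\in\Z^d}K(x)\overline{K(x\gamma)}\int_G\Omega\big(xga(P)\big)\,\psi_B(g)\,\overline{\psi_B(\gamma^{-1}g)}\der g.
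\]
Insert the definitions of the two factors $\psi_B$, with variables $s_1$ and $s_2$, and substitute $g=\sigma(x/P)g'v_{s_1}$. Only $x\in P\Dcal$ and $g'\in\Ncal$ contribute. The factor $\Omega$ becomes $\Omega(P\ee g'v_{s_1}a(P))$, which is independent of $x$ and $\gamma$. Put $s=s_1-s_2$. By \eqref{eq:volume} it suffices to bound, uniformly in $g'\in\Ncal$, the quantity
\begin{equation}\label{eq:pairs}
B^{-n}\int_{|s|\le2B}\sum_{\gamma\in\Gamma}P^{-d}\Big|\sum_{x\in\Z^d}K(x)\overline{K(x\gamma)}\,\Xi_{\gamma,s}(x)\Big|\der s,
\end{equation}
where
\[
\Xi_{\gamma,s}(x)=\psi_1(g_x)\,\overline{\psi_1(\gamma^{-1}g_xv_s)},\qquad g_x=\sigma(x/P)g'.
\]
The function $\Xi_{\gamma,s}$ is smooth and supported in $P\Dcal$. If $\Xi_{\gamma,s}(x)\ne0$, then
\begin{equation}\label{eq:gamma}
\gamma=g_xv_s\tilde g^{-1}\qquad\text{with }g_x,\tilde g\in C.
\end{equation}
In particular $\lVert\gamma\rVert\le cB$, and there are $O(1)$ such $\gamma$ for each $(x,s)$. We divide the $\gamma$ into three classes.

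First suppose $\gamma\ee^T=\ee^T$. Then $v_s\zeta=g_x^{-1}\ee^T$ is bounded, where $\zeta=\tilde g^{-1}\ee^T$. The column $\zeta$ is bounded, and its last entry is $(\ee\tilde g^{-1})_d\gg1$. This forces $|s|\ll1$. So these $\gamma$ contribute $O(B^{-n})$ to \eqref{eq:pairs}.

Next suppose $\gamma\in\Bcal$. For given $x$ and $\gamma$, the set of $s$ allowed by \eqref{eq:gamma} has measure $O(1)$. Each row of $\gamma^{-1}=\tilde gv_{-s}g_x^{-1}$ has the form $\lambda\ee g_x^{-1}+O(1)$ with $\lambda\ll B$. By \eqref{eq:position} it lies in $\Tcal_{z'/z_d}$ for every $z$ in the unit cube centred at $x$. Comparing the sum over $x$ with an integral over $z$, we find that these $\gamma$ contribute $\ll B^{-n}\int_{|t|\le c}N_\Bcal(t)\der t$.

For the remaining $\gamma$ we use the smoothness of $\Xi_{\gamma,s}$. Each derivative of a function $g\mapsto\phi(gb)$ costs a factor $O(\lVert b\rVert\lVert b^{-1}\rVert)$ beyond the derivative of $\phi$. For $b=v_s$ this factor is $O(B^2)$. For $b=v_sa(T)$ with $T=P^{\alpha_i}$ and $i$ early, it is
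\[
\ll T^{d/n}(1+BT^{-d/n})^2\ll ZB^2.
\]
Hence the derivatives of $\Xi_{\gamma,s}$ of order $j$ are $O((ZB^2/P)^j)=O(L^{-j})$.

Fix $s$, and apply a smooth partition of unity with $O((P/L)^d)$ cubes of side $2L$ covering $P\Dcal$. Within one cube, $g_xv_s$ changes by right multiplication by $1+O(B^2L/P)$, which is bounded. So only $O(1)$ elements $\gamma$ occur for each cube. Each of them contributes $O(L^d\Acal_L(K\overline{K^\gamma}))$ to the sum over $x$. This gives the first term of the claimed bound.
\end{proof}

\subsection{Almost periodic functions}

\begin{proposition}\label{prop:major}
There is $\kappa_1\in(0,1)$, depending only on $d$ and the times, with the following property. Let $\Phi$ be balanced of complexity $P^{\kappa_1}$. Let $K(x)=K_0(x)\,e(\Lambda(x/P))$, where $K_0$ is periodic modulo an integer $r\le P^{\kappa_1}$ and $\Lambda$ is a real polynomial of degree at most $k$ with coefficients $O(P^{\kappa_1})$. Then $S(K)\ll P^{-\kappa_1}$.
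\end{proposition}
\begin{proof}
Let $\alpha$ be the smallest gap in the sequence $0,\alpha_1,\dots,\alpha_l,1$, and take $B=P^{\alpha/4}$. We first show that a balanced weight of complexity $Z\le B$ satisfies
\begin{equation}\label{eq:periodic}
S(K_0)\ll(rZ)^{O(1)}B^{-\kappa_0}.
\end{equation}
All indices are late, so $\psi_1=\psi$. The function $\phi_y(g)=\sum_\gamma K_0(y\gamma)\psi(\gamma^{-1}g)$ depends only on $y$ modulo $r$, and $\phi_y(\gamma g)=\phi_{y\gamma}(g)$. Hence $\phi_y$ is invariant under the principal congruence subgroup $\Gamma(r)$, and its mean $m=O(1)$ is the same for all primitive $y$. Its $C^{j_0}$-norm is $O(Z^{j_0})$. Apply Lemma~\ref{lem:ergodic} to each of the at most $r^d$ functions $\phi_y$, and use $[\Gamma:\Gamma(r)]\le r^{d^2}$. This gives
\[
\int_\Fcal\max_{y\in\Zp}|\Kcal(y,g)-m|^2\der g\ll(rZ)^{O(1)}B^{-2\kappa_0}.
\]
By Lemma~\ref{lem:average} and \eqref{eq:rogers}, it remains to bound
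\[
I=\int_X\omega^*(za(P))\prod_{i=1}^lf_i(za(P^{\alpha_i}))\der z,\qquad
\omega^*(\Gamma g)=\sum_{y\in\Zp}\omega(yg)f_0(\Gamma g\sigma(yg)).
\]
If $l=0$, unfold to $(\Gamma\cap H)\backslash G$ and write $g=h\sigma(\eta)^{-1}$. This shows that $I$ is a constant multiple of $\int\omega\int_Yf_0=0$. If $l\ge1$, then $I=\int_Xf_1\Upsilon$ with
\[
\Upsilon(z)=\omega^*(za(P^{1-\alpha_1}))\prod_{i=2}^lf_i(za(P^{\alpha_i-\alpha_1})).
\]
By \eqref{eq:rogers} and the derivative bounds in the proof of Lemma~\ref{lem:average}, we have $\lVert\Upsilon\rVert_2\ll1$ and $\lVert\Upsilon(\cdot\,v_s)-\Upsilon\rVert_2\ll ZBP^{-\alpha}\le B^{-2}$ for $|s|\le B$. Up to $O(B^{-2})$ we may therefore replace $f_1$ by $\int\chi_B(s)f_1(\cdot\,v_{-s})\der s$. Since $f_1$ has mean zero, Lemma~\ref{lem:ergodic} gives $I\ll B^{-\kappa_0}$. This proves \eqref{eq:periodic}.

Now take $Z=P^{2\kappa_1}$. By a smooth partition of unity in $\eta_d$, write $\omega$ as a sum of $O(Z)$ functions $\omega_j$ on whose supports $\eta_d=j/Z+O(1/Z)$. On the $j$-th piece, \eqref{eq:position} gives
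\[
\Lambda(x/P)=\Lambda(jZ^{-1}\ee g^{-1})+O(P^{-\kappa_1}).
\]
The functions $\psi(g)\,e(\Lambda(jZ^{-1}\ee g^{-1}))$ and $\omega_j$ define a balanced weight of complexity $Z$. Thus \eqref{eq:periodic} yields $S(K)\ll P^{-\kappa_1}+P^{O(\kappa_1)}B^{-\kappa_0}$, which suffices if $\kappa_1$ is small.
\end{proof}

\section{Approximate symmetries of forms}\label{sec:symmetries}
Let $F_1,\dots,F_R$ be a regular system of degrees at most $k$ over an algebraically closed field $\K$. We call $M\in\GL_d(\K)$ \emph{exceptional} if
\[
\dim\Sigma(F^M-F)>2d/3
\]
for some non-trivial linear combination $F$ of forms $F_i$ of a common degree. A linear change of variables shows that $M$ is exceptional if and only if $M^{-1}$ is.

\subsection{The dimension of the exceptional set}

\begin{lemma}\label{lem:codimension}
Let $m=\lfloor d/3\rfloor$. The exceptional matrices lie in a closed set of dimension at most $d^2-m^2+R-1$, whose total degree is bounded in terms of $d$, $k$ and $R$.
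\end{lemma}
\begin{proof}
Being exceptional is expressed by a first order formula in the entries of $M$ and the coefficients of the forms. By quantifier elimination for algebraically closed fields, the exceptional set is constructible of bounded complexity, uniformly in $\K$ and in the forms. This gives the bound for the degree of its closure.

For the dimension we may assume that all $F_i$ have the same degree $j$. We write gradients as columns, so that $\nabla F^M(x)=M\nabla F(xM)$. Let $\mathcal{I}$ be the set of tuples $([F],M,x_1,\dots,x_m)$, with $[F]\in\mathbb{P}^{R-1}$, $M\in\GL_d$ and $x_i\in\K^d$, for which the $x_i$ are linearly independent, the $\nabla F(x_i)$ are linearly independent, and
\[
M\nabla F(x_iM)=\nabla F(x_i)\qquad(1\le i\le m).
\]
Fix $[F]$, the $x_i$ and the vectors $y_i=x_iM$. Then $M$ is prescribed on $m$ independent rows $x_i$ and on $m$ independent columns $\nabla F(y_i)$. It therefore lies in an affine space of dimension $(d-m)^2$. Hence
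\[
\dim\mathcal{I}\le R-1+2md+(d-m)^2=R-1+d^2+m^2.
\]

Now let $M$ be exceptional, and let $A$ be an irreducible component of $\Sigma(F^M-F)$ of dimension at least $2m$. Every fibre $\{\nabla F=b\}$ has dimension at most $\dim\Sigma(F)\le m$, because the cone $\{\nabla F(x)=x_0^{j-1}b\}$ in $\K^{d+1}$ meets the hyperplane $x_0=0$ in $\Sigma(F)$. So both $A$ and $\nabla F(A)$ have dimension at least $m$, and each contains $m$ independent vectors. The two independence conditions thus define non-empty open subsets of the irreducible variety $A^m$. It follows that the fibre of $\mathcal{I}$ over $M$ has dimension at least $2m^2$. The exceptional set therefore has dimension at most $\dim\mathcal{I}-2m^2$.
\end{proof}

\subsection{Integer matrices with rows in a tube}

\begin{lemma}\label{lem:tube}
Assume that $\K$ has characteristic zero or at least $B$. Let $1\le b\le d$ be an integer, and let $\Vcal\subseteq\mathrm{M}_d(\K)$ be a closed set of bounded total degree and dimension at most $d^2-bd$. Let $N(t)$ be the number of integer matrices with all rows in $\Tcal_t$ whose image lies in $\Vcal$. Then
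\[
\int_{|t|\le c}N(t)\der t\ll B^{d-b+1}(\log2B)^b.
\]
\end{lemma}
\begin{proof}
Let $B_1\ge\dots\ge B_d$ be the reciprocals of the successive minima of $\Z^d$ with respect to $\Tcal_t$. Then $1\ll B_j\ll B$, and $\prod B_j\asymp\operatorname{vol}(\Tcal_t)\asymp B$ by Minkowski's second theorem. There is a basis of $\Z^d$ whose $j$-th vector lies in $O(B_j^{-1})\Tcal_t$; see \cite[Ch.~V and VIII]{Ca59}. Let $m_1,\dots,m_d\in\Z^d$ be the dual basis. Cramer's rule gives
\begin{equation}\label{eq:dual}
|m_j\cdot y|\ll\operatorname{vol}(\Tcal_t)\prod_{i\ne j}B_i^{-1}\ll B_j\qquad(y\in\Tcal_t).
\end{equation}
In this basis our matrices lie in a box having $d$ sides of length $O(B_j)$ for each $j$. On each side, the map from $\Z$ to $\K$ has bounded fibres. Lemma~\ref{lem:box} gives
\begin{equation}\label{eq:boxcount}
N(t)\ll\prod_{j\le d-b}B_j^d\asymp B^d\prod_{j>d-b}B_j^{-d}.
\end{equation}

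Fix dyadic numbers $A_j\ge1$ for $j>d-b$, and consider those $t$ for which $B_j\asymp A_j$. Taking $y=(y',0)$ and $y=B(t,1)$ in \eqref{eq:dual}, we obtain
\[
|m_j'|\ll A_j,\qquad\dist{m_j'\cdot t}\ll A_j/B\qquad(j>d-b).
\]
At least $b-1$ of these vectors $m_j'\in\Z^n$ are linearly independent. Independent integer vectors define a measure preserving map $\T^n\to\T^{b-1}$, and there are $O(A_j^n)$ choices for $m_j'$. So the set of $t$ under consideration has measure
\[
\ll B^{1-b}\prod_{j>d-b}A_j^{d}.
\]
Multiply this by \eqref{eq:boxcount} and sum over the $O((\log2B)^b)$ choices of the $A_j$.
\end{proof}

\begin{corollary}\label{cor:correlation}
Assume that $d\ge400R$ and that $\K$ has characteristic zero or at least $B$. In the setting of Section~\ref{sec:trick},
\[
|S(K)|^2\ll B^{-d/10}+\max_\gamma\Acal_L\big(K\overline{K^\gamma}\big),
\]
where $\gamma$ runs over the elements of $\Gamma$ with $\lVert\gamma\rVert\le cB$ and $\gamma\ee^T\ne\ee^T$ whose image in $\GL_d(\K)$ is not exceptional. The bound is uniform in $\K$ and in the forms.
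\end{corollary}
\begin{proof}
Apply Proposition~\ref{prop:correlation} with $\Bcal$ the set of $\gamma$ whose image is exceptional. By Lemma~\ref{lem:codimension} we may use Lemma~\ref{lem:tube} with
\[
b=\Big\lfloor\frac{m^2-R+1}d\Big\rfloor\ge\frac d9-\frac32.
\]
The contribution of $\Bcal$ is then $O(B^{2-b}(\log2B)^b)$, and $b-2>d/10$ because $d\ge400$.
\end{proof}

\section{Exponential sums}\label{sec:sums}
Let the forms be as in Theorem~\ref{thm:main}. We add the linear form $F_0(x)=x_d$, of degree $k_0=1$, and put
\[
K_\theta(x)=e\big(\theta_0F_0(x)+\dots+\theta_RF_R(x)\big)\qquad(\theta\in\T^{R+1}).
\]
Let $R_j$ be the number of forms of degree $j$. Define an integer $\nu$ as follows: start from $\nu=0$, run in decreasing order through the degrees $j\ge2$ which occur, and each time replace $\nu$ by $j\nu+R_j$. Then $R\le\nu\le(k-1)!\,R$, and $\nu=R$ if all degrees are equal. Either hypothesis of Theorem~\ref{thm:main} therefore implies
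\begin{equation}\label{eq:d}
d\ge50\,\nu Rk2^k.
\end{equation}
For $1\le Q\le Q_1:=P^{1.1(k_*+1)}$ put
\[
B=Q^{20/d},\qquad E=Q^{3\cdot2^k/d},\qquad D=Z^{2k}E^{k-1}B^{k^2},
\]
and define $L$ by \eqref{eq:L}. We have $k_*+1\le\frac32Rk$ and $3\cdot2^k+20k\le13\cdot2^k$, so \eqref{eq:d} gives $EB^k\le P^{0.43}$. For small $\varepsilon$ it follows that
\begin{equation}\label{eq:range}
ZEB^k\le P^{1/2}.
\end{equation}
In particular $(BZ)^2\le P$.

Let $\Maj(Q)$ be the set of $\theta$ for which there are integers $1\le r\le D^\nu$ and $1\le r_0\le ZB$ with
\[
\dist{r\theta_i}\le D^\nu P^{-k_i}\quad(1\le i\le R),\qquad\dist{rr_0\theta_0}\le Z^2B^kD^\nu P^{-1}.
\]
These sets increase with $Q$. Their measure satisfies
\begin{equation}\label{eq:measure}
|\Maj(Q)|\ll Z^3B^{k+1}D^{\nu(R+2)}P^{-k_*-1}\le Z^{O(1)}Q^{0.84}P^{-k_*-1}.
\end{equation}
Indeed, $d$ times the exponent of $Q$ in the middle expression is
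\[
20(k+1)+\nu(R+2)\big(3(k-1)2^k+20k^2\big)\le42\,\nu Rk2^k.
\]

\subsection{Weyl's inequality}
The next lemma is standard apart from the uniformity in the coefficients. We descend through the degrees, as in \cite{BH17}, and treat each degree by the argument of Dietmann \cite{Di15} and Schindler \cite{Sc15}.

\begin{lemma}\label{lem:weyl}
Let $G_0$ be a non-zero integral linear form with coefficients $O(B)$. For $1\le i\le R$ let $G_i$ be an integral form of degree $k_i$ with coefficients $O(B^k)$. Assume that $\dim\Sigma(F)\le2d/3$ for every non-trivial linear combination $F$ of forms $G_i$ of a common degree at least two. If $P$ is large and $\theta\notin\Maj(Q)$, then
\[
\Acal_L\big(e(\theta_0G_0+\dots+\theta_RG_R)\big)\le ZQ^{-2}.
\]
\end{lemma}
\begin{proof}
Suppose that one of the averages defining $\Acal_L$ exceeds $ZQ^{-2}$. We run through the degrees $j$ which occur, ending with $j=1$. On reaching $j$ we will have an integer $r\ge1$ and a number $\Delta$ with
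\begin{equation}\label{eq:induction}
r\le\Delta,\qquad\dist{r\theta_i}\le\Delta P^{-k_i}\quad\text{whenever }k_i>j.
\end{equation}
For $j=k$ we take $r=\Delta=1$. For $j\ge2$ we shall extend \eqref{eq:induction} to the indices with $k_i=j$, with a new $r$ and with $\Delta$ replaced by $D^{R_j}\Delta^j$. By the definition of $\nu$ we then reach $j=1$ with $\Delta=D^\nu$.

Put $L'=P/(Z\Delta B^k)$, so that $rL'\le L$, and suppose for now that $L'\ge1$. For $k_i>j$ write $\theta_i=b_i/r+\theta_i'$ with $b_i\in\Z$ and $|\theta_i'|\le\Delta P^{-k_i}/r$. Split the sum by a smooth partition of unity at scale $rL'$ and into residue classes modulo $r$. This gives $O((L/L')^d)$ pieces. On each piece write $x=x_1+ry$ with $|y|\ll L'$. The factor $e(b_iG_i(x)/r)$ is then constant. As a function of $y/L'$, the phase $\theta_i'G_i(x)$ has derivatives of each order $m\ge1$ bounded by
\[
\ll|\theta_i'|\,B^kP^{k_i-m}(rL')^m\le\Delta B^kL'/P\le1.
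\]
We absorb these phases into the weight. It follows that for some $x_1$, and some $W'$ with bounded support and bounded $C^J$-norm,
\begin{equation}\label{eq:large}
\Big|\sum_{y\in\Z^d}W'(y/L')\,e\Big(\sum_{k_i\le j}\theta_iG_i(x_1+ry)\Big)\Big|\gg ZQ^{-2}L'^{\,d}.
\end{equation}

Let $j\ge2$. If $L'<E$, then $j<k$ by \eqref{eq:range}. In that case $D\Delta^jP^{-j}\ge E^{k-1}L'^{-j}\ge1$, and the extension holds trivially with the same $r$. So assume $L'\ge E$. Remove $W'$ from \eqref{eq:large} by partial summation and apply Lemma~\ref{lem:birch}. Since $Q^{2^j}\le E^{d/3}$, there are
\begin{equation}\label{eq:many}
\gg Z(\log P)^{-d}E^{(j-1)d-d/3}
\end{equation}
tuples $h$ with $|h|_\infty\le E$ and
\[
\Big\lVert\sum_{k_i=j}r^j\theta_i\Psi_m^{G_i}(h)\Big\rVert_\T\le E^{j-1}L'^{-j}\qquad(1\le m\le d).
\]

We claim that the vectors $(\Psi_m^{G_i}(h))_{k_i=j}$, for these $h$ and all $m$, span $\R^{R_j}$. Otherwise there is a non-trivial combination $F$ of the $G_i$ of degree $j$ such that all these $h$ lie on the cone $\Psi_1^F=\dots=\Psi_d^F=0$. This cone meets the diagonal $h_1=\dots=h_{j-1}$ in $\Sigma(F)$, so its dimension is at most $(j-2)d+2d/3$. Then Lemma~\ref{lem:box} contradicts \eqref{eq:many}.

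Choose $R_j$ independent vectors among them, and let $r'$ be the absolute value of their determinant. Their entries are integers of size $O(B^kE^{j-1})$, so $1\le r'\le D^{R_j}$. For $k_i=j$, Cramer's rule gives
\[
\dist{r'r^j\theta_i}\ll(B^kE^{j-1})^{R_j-1}E^{j-1}L'^{-j}\le Z^{-1}D^{R_j}\Delta^jP^{-j}.
\]
For $k_i>j$ we have $\dist{r'r^j\theta_i}\le r'r^{j-1}\Delta P^{-k_i}$. The extension therefore holds with $r'r^j$ in place of $r$.

Finally let $j=1$, and let $r_0\le ZB$ be the absolute value of a non-zero coefficient of $G_0$. We claim that $\dist{rr_0\theta_0}\le Z/L'$. This is trivial if $L'<1$. If $L'\ge1$ and the claim fails, then $J$ summations by parts bound the left side of \eqref{eq:large} by $O(Z^{-J}L'^{\,d})$, a contradiction for large $J$. Hence $\theta\in\Maj(Q)$.
\end{proof}

\subsection{Integration over the torus}

\begin{proposition}\label{prop:circle}
Let $P=q$. There is $\kappa_2>0$ such that the following hold for all small $\varepsilon$, uniformly in $N\in\Z^R$.
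\begin{enumerate}
\item Every balanced weight $\Phi$ of complexity $Z$ satisfies
\[
\sum_{p\in\Pcal_q(N)}\Phi(p,q)\ll Z^{O(1)}q^{n-k_*-\kappa_2}.
\]
\item The number of $p\in\Pcal_q(N)$ with $p/q$ in a fixed bounded set is $\ll Z^{O(1)}q^{n-k_*}$.
\end{enumerate}
\end{proposition}
\begin{proof}
By orthogonality, the sum in (1) has absolute value at most $P^d\int_{\T^{R+1}}|S(K_\theta)|\der\theta$. Let $\gamma$ be as in Corollary~\ref{cor:correlation}, with $\K=\C$. The forms $G_i=F_i-F_i^\gamma$ satisfy the hypotheses of Lemma~\ref{lem:weyl}; in particular $G_0\ne0$ because $\gamma\ee^T\ne\ee^T$. As $B^{-d/10}=Q^{-2}$, we conclude that
\[
S(K_\theta)\ll ZQ^{-1}\qquad\big(\theta\notin\Maj(Q),\ 1\le Q\le Q_1\big).
\]
Put $Q_0=P^{\kappa_1/2}$. A dyadic decomposition of $[Q_0,Q_1]$ and \eqref{eq:measure} give
\[
\int_{\T^{R+1}\setminus\Maj(Q_0)}|S(K_\theta)|\der\theta\ll Z^{O(1)}\big(Q_0^{-0.16}P^{-k_*-1}+Q_1^{-1}\big).
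\]
For $Q=Q_0$ and small $\varepsilon$ we have $Z^2B^kD^\nu\le P^{\kappa_1}$. So on $\Maj(Q_0)$ every $\theta_i$ is within $P^{\kappa_1-k_i}$ of a fraction with denominator $rr_0\le P^{\kappa_1}$. Thus $K_\theta$ has the form required in Proposition~\ref{prop:major}, and
\[
\int_{\Maj(Q_0)}|S(K_\theta)|\der\theta\ll Z^{O(1)}Q_0\,P^{-k_*-1-\kappa_1}.
\]
This proves (1) with $\kappa_2=0.08\,\kappa_1$.

For (2), majorize the range of $x=(p,q)$ by $W(x/P)$ with a fixed $W\in C_c^\infty(\R^d)$, enlarging $c$ if necessary. A partition of unity gives $P^{-d}\sum_xW(x/P)K_\theta(x)\ll\Acal_L(K_\theta)$. This is always $O(1)$. By Lemma~\ref{lem:weyl} with $G_i=F_i$, it is $O(ZQ^{-2})$ outside $\Maj(Q)$. The same dyadic decomposition, now of $[1,Q_1]$, bounds the integral over $\theta$ by $Z^{O(1)}P^{-k_*-1}$.
\end{proof}

\section{Primitive rational points on varieties}\label{sec:proofs}
Write each $f_i$ as the sum of its mean and a function of mean zero, and expand the product. Then $\ff-\mu(\ff)$ is a sum of terms, each containing at least one factor of mean zero. In each term, discard the times $\alpha_i$ whose factor is a constant. What remains is balanced. It therefore suffices to treat balanced $\ff$ and, in Theorem~\ref{thm:modq}, the function $\ff=1$.

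\begin{proof}[Proof of Theorem~\ref{thm:main}]
Let $\ff$ be balanced, $P=q$ and $Z=q^\varepsilon$. Apply Proposition~\ref{prop:circle}(2) with a much smaller value of $\varepsilon$. It shows that $O(q^{n-k_*+\varepsilon/2})$ points $p\in\Pcal_q(N)$ satisfy $|p|\ll q$. By Lemma~\ref{lem:thickening} and Proposition~\ref{prop:circle}(1),
\[
\sum_{p\in\Pcal_q(N)}w(p/q)\,\ff(p,q)\ll q^{n-k_*}\big(q^{O(\varepsilon)-\kappa_2}+q^{-\varepsilon/2}\big).
\]
Since $\kappa_2$ does not depend on $\varepsilon$, a small choice of $\varepsilon$ proves the theorem.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:grids}]
A signed permutation of the coordinates with determinant $1$ preserves both regularity and $\Delta_x$. Using a partition of unity, we may therefore assume that $W$ is supported in $\HH$. Choose $\varrho_t\in\SO(d)$, depending smoothly on $t\in\R^n$, with $(t,1)\varrho_t=|(t,1)|\ee$. Then $h(t)=u_t^{-1}\varrho_t\,a(|(t,1)|)$ lies in $H$. For $x=(p,q)$ and $t=p/q$, the grid $\Delta_x$ is represented by
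\[
\Gamma\varrho_t\,a(|x|)=\Gamma u_ta(q)\cdot a(q)^{-1}h(t)a(q).
\]
By \eqref{eq:conj}, the last factor is within $O(q^{-d/n})$ of the block diagonal part $\bar h(t)$ of $h(t)$.

Fix $q\asymp P$, and split the function $t\mapsto W(q(t,1)/P)$ by a smooth partition of unity at scale $P^{-\varepsilon}$. On each piece replace $\bar h(t)$ by its value $\bar h$ at the centre. By Proposition~\ref{prop:circle}(2), this costs $O(P^{n-k_*-\varepsilon/2})$ in total. Now apply Theorem~\ref{thm:main} to each piece, with $l=0$ and $f_0=f(\cdot\,\bar h)$, which has the same mean as $f$. The errors add up to $O(P^{n-k_*-\kappa+O(\varepsilon)})$. Choose $\varepsilon$ small and sum over $q$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:modq}]
We may assume that $q$ is large. Let $\phi_1,\dots,\phi_R$ be the polynomials defining $V$, and put $\phi_\tau=\sum\tau_i\phi_i$ for $\tau\in\F_q^R$. The indicator function of $V$ is $q^{-R}\sum_\tau e(\phi_\tau/q)$.

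Let $\tau\ne0$, and let $j$ be the largest degree of a $\phi_i$ with $\tau_i\ne0$. The homogeneous part $F_\tau$ of degree $j$ of $\phi_\tau$ is a non-trivial combination of leading forms. By smoothness, $\Sigma(F_\tau)$ has dimension at most $R$, and in particular $F_\tau\ne0$. Lemma~\ref{lem:katz}, in $n$ variables and with $L=q$, gives
\[
q^{R-n}\sum_{p\bmod q\,\in\,V}w(p/q)=\int w+O\big(q^{-1}+q^{R-(n-R)/2}\big).
\]
The $O(1)$ terms with $p\equiv0\pmod q$ are negligible, so this settles the case $\ff=1$. It also shows that $O(q^{n-R})$ vectors $p$ with $|p|\ll q$ reduce to a point of $V$.

Now let $\ff$ be balanced and $P=q$. By Lemma~\ref{lem:thickening} it suffices to show that a balanced weight $\Phi$ of complexity $Z$ satisfies
\begin{equation}\label{eq:final}
\sum_{\tau\in\F_q^R}\Big|q^{-n}\sum_{\gcd(p,q)=1}e\big(\phi_\tau(p)/q\big)\,\Phi(p,q)\Big|\ll Z^{O(1)}q^{-\kappa_2}.
\end{equation}
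For $\tau=0$, apply Proposition~\ref{prop:circle}(1) to the single form $x_1^2+\dots+x_d^2$, which is allowed since $d\ge400$, and sum over its $O(q^2)$ relevant values.

For $\tau\ne0$, the corresponding term of \eqref{eq:final} is at most $q\sup_{\theta_0}|S(K)|$, where
\[
K(x)=e\big(\phi_\tau(x')/q+\theta_0x_d\big).
\]
Regarded as a form in $d$ variables over $\overline{\F}_q$, the form $F_\tau$ has $\dim\Sigma(F_\tau)\le R+1\le d/3$. So Corollary~\ref{cor:correlation} applies to the system consisting of $F_\tau$ alone. Take $B=q^{1/13}$. If $\gamma$ is not exceptional, then $\phi_\tau-\phi_\tau^\gamma$ has leading form $F_\tau-F_\tau^\gamma$, and Lemma~\ref{lem:katz} gives
\[
\Acal_L\big(K\overline{K^\gamma}\big)\ll q^{5d/6}L^{-d}=Z^dq^{-d/78}.
\]
Since $B^{-d/10}=q^{-d/130}$, we obtain $S(K)\ll Z^dq^{-d/260}$. Finally $R+1\le d/300$ and $d>600$, so the terms with $\tau\ne0$ contribute
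\[
\ll Z^dq^{R+1-d/260}\le Z^dq^{-d/1950}\le Z^dq^{-0.3}.
\]
This proves \eqref{eq:final}, and with it the theorem.
\end{proof}

\end{document}
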